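# A short proof of cocycle superrigidity for outer automorphism groups of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guirardel, Horbez and Lécureux proved that every cocycle from an ergodic probability measure preserving action of a higher rank group or lattice to $\mathrm{Out}(H)$, with $H$ torsion-free hyperbolic, is cohomologous to a cocycle with finite range. We give a short proof. It combines relative property (T) with a continued fraction expansion for arcs in $\mathbb R$-trees.

## 1. Introduction

Let a locally compact group $\Gamma$ act on a standard probability space $(X,\mu)$, preserving $\mu$. A *cocycle* into a countable group $\Lambda$ is a Borel map $c:\Gamma\times X\to\Lambda$ with $c(gg',x)=c(g,g'x)c(g',x)$ for all $g,g'$ and almost every $x$. It is *cohomologous* to the cocycles $b(gx)^{-1}c(g,x)b(x)$, where $b:X\to\Lambda$ is Borel.

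**Theorem** ([GHL, Theorem 1]). *Let $G_0=\prod_{i=1}^r\mathbf G_i(\mathbf k_i)$, where $\mathbf k_i$ is a local field and $\mathbf G_i$ is a connected almost $\mathbf k_i$-simple algebraic group of $\mathbf k_i$-rank at least $2$. Let $\Gamma$ be $G_0$ or a lattice in $G_0$, with an ergodic measure preserving action on a standard probability space $X$. Let $H$ be a torsion-free hyperbolic group. Then every cocycle $\Gamma\times X\to\mathrm{Out}(H)$ is cohomologous to a cocycle with values in a finite subgroup.*

**Previous work.** For homomorphisms, the result is due to Kaimanovich–Masur and Farb–Masur for mapping class groups [KM, FM], to Bridson–Wade for $\mathrm{Out}(F_N)$ [BW], and to Haettel, with an appendix by Guirardel and Horbez, in general [Ha]. For cocycles, the only proof I know is that of [GHL]. Derimay [De] extends it to lattices in Euclidean buildings, with the same treatment of the target.

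The proof in [GHL] uses JSJ theory to reduce to mapping class groups and free products. It then applies the Bader–Furman Weyl group method and an argument of Spatzier–Zimmer. This requires hyperbolicity of curve graphs and relative free factor graphs, descriptions of their boundaries, amenability of the boundary actions (from [BGH] for free products), and a barycenter map on triples of boundary points.

**What is new.** The proof below uses none of these tools, and it does not use the Rips machine. It treats all $H$ at once, and it has two main steps.

1. Following an unbounded cocycle along a singular diagonal element gives a random $\mathbb R$-tree. Its bi-Lipschitz class is invariant under a subgroup $Q$ such as $\mathrm{SL}_2\ltimes\mathbf k^2$.
2. Unless the tree directly displays a splitting of $H$, a typical arc has a sequence of *best returns* in $H$. The tail of this sequence depends only on the germ of the arc, and not on the metric. Averaging along it gives almost $Q$-invariant vectors, which relative property (T) forbids.

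Splittings are handled by induction. I do not reprove the other results of [GHL], such as the barycenter map or the versions for general free products and relatively hyperbolic groups.

Several ideas have precedents. Step 1 is a form of the Mautner phenomenon, and Paulin [P2] used bi-Lipschitz maps of limit trees induced by commuting automorphisms. Condition (i) of Proposition 3 is modelled on Ozawa's bi-exactness [BO, Ch. 15]. Common tails of folding paths are used in [BGH]. Lemma 1 reproves elementary facts from [GHL, §3]. For free groups, Lemma 5 is due to Guirardel [Gu, Cor. 5.4]; see also [NPR].

## 2. Quoted results

### Algebraic groups

From now on $G=\mathbf G(\mathbf k)$, where $\mathbf G$ is simply connected, almost $\mathbf k$-simple, and of rank at least $2$ over a local field $\mathbf k$.

**(F1)** (Howe–Moore [HM].) In a unitary representation of $G$ without nonzero invariant vectors, matrix coefficients vanish at infinity.

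**(F2)** (Kazhdan; see [BHV, §§1.4–1.6].) There is a proper continuous homomorphism to $G$ from $\mathrm{SL}_3(\mathbf k)$ or $\mathrm{Sp}_4(\mathbf k)$. Their block upper triangular subgroups $\mathrm{SL}_2(\mathbf k)\ltimes U$ have property (T) relative to $U$. Here $U$ is $\mathbf k^2$ or the group of symmetric $2\times2$ matrices, respectively.

Let $Q\le G$ be the image of $\mathrm{SL}_2(\mathbf k)\ltimes U$. Let $a\in G$ be the image of $\mathrm{diag}(t,t,t^{-2})$ or $\mathrm{diag}(t,t,t^{-1},t^{-1})$, where $|t|>1$. Then:

* **(Q1)** $a^n\to\infty$, and $\{a^{-n}qa^n:n\ge0\}$ is relatively compact for each $q\in Q$.
* **(Q2)** If a unitary representation of $G$ has unit vectors $v_k$ with $\|qv_k-v_k\|\to0$ for each $q\in Q$, then it has a nonzero $G$-invariant vector.

For (Q2), convolve the $v_k$ with a fixed continuous compactly supported probability density on $Q$, to make the convergence uniform on compact sets. Then (F2) gives a $U$-invariant vector, and (F1) applies.

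**(F3)** (Borel–Tits; see [Ma, I.1.5.5, I.2.3.1].) The $\mathbf k_i$-points of the simply connected cover of $\mathbf G_i$ have cocompact image in $\mathbf G_i(\mathbf k_i)$.

### Hyperbolic groups

Let $H$ be torsion-free hyperbolic, with finite symmetric generating set $S$, word length $|g|$ and stable length $\|g\|$. Every nontrivial element lies in a unique maximal cyclic subgroup, and this subgroup is malnormal. We write $\mathrm{Prob}(D)\subset\ell^1(D)$ for the probability measures on a countable set $D$.

**(F4)** (Adams [Ad]; see [BO, Thm. 5.3.15].) There are Borel maps $m_k:\partial H\to\mathrm{Prob}(H)$ with $\|m_k(hz)-h\,m_k(z)\|_1\to0$ for all $h\in H$ and $z\in\partial H$.

An *arc* in an $\mathbb R$-tree is a nondegenerate compact segment. Arc stabilisers are pointwise stabilisers.

**(F5)** (Bestvina, Paulin; see [P1] and [Be, §3].) Let $\phi_n\in\mathrm{Aut}(H)$ minimise $L_n=\max_{s\in S}|\phi_n(s)|$ in its outer class, and suppose $L_n\to\infty$. Through the $\phi_n$, the group $H$ acts on the asymptotic cone $\lim_\omega(H,d/L_n)$ based at $p=(1)_n$. The cone is an $\mathbb R$-tree with no global fixed point. The translation length of $h$ is $\lim_\omega\|\phi_n(h)\|/L_n$. The convex hull $T$ of $Hp$ has cyclic arc stabilisers.

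We need three standard complements.

* *$T$ is the unique minimal invariant subtree.* The point $p$ minimises $\max_s d(y,sy)$. If $p$ were outside the minimal subtree, moving it slightly towards that subtree would lower this maximum.
* *Arc stabilisers in $T$ are trivial or maximal cyclic.* If an axis of $g\in H\setminus\{1\}$ is at distance $\rho$ from $1$, then $|g|\le2\rho+\|g\|+O(1)$. Also $|g^j|\ge2\rho+j\|g\|-O(1)$ for all $j\ge j_0$, where $j_0$ depends only on $(H,S)$. Hence $d(x,gx)\le j_0\,d(x,g^jx)+O(1)$ for all $x\in H$ and $j\ge1$. So an element and its nontrivial powers have the same fixed points in the cone.
* *$H$ fixes no end of the cone.* Such an end would be an end of every axis, hence of $T$. Any two elements of $[H,H]$ would then fix a common ray of $T$ and commute. This is impossible, because $\mathrm{Out}(H)$ is infinite and so $H$ is not cyclic.

A *splitting* of $H$ will mean a minimal simplicial $H$-tree, without inversions or vertices of valence $2$, whose edge stabilisers are trivial or maximal cyclic.

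**(F6)** The number of edge orbits of a splitting is bounded in terms of $H$ (Bestvina–Feighn [BF]). Vertex stabilisers are quasiconvex, hence hyperbolic [Bo, Prop. 1.2].

The bound in [BF] is stated for reduced trees. In our setting, a non-reduced vertex of the quotient graph has valence $2$, with one trivial and one nontrivial edge group. Collapsing the nontrivial edge at each such vertex gives a reduced tree and keeps at least a third of the edge orbits.

## 3. Rigid groups

Let $c:G\times X\to\Lambda$ be a cocycle and $D$ a countable $\Lambda$-set. Then $G$ acts on $X\times D$ by $g(x,d)=(gx,c(g,x)d)$. This action preserves the product $|\cdot|$ of $\mu$ with counting measure. Invariance of sets is always understood modulo null sets.

Call $\Lambda$ *rigid* (for $G$) if, for every probability measure preserving $G$-space $X$ and every cocycle, $X\times\Lambda$ has an invariant set of finite positive measure. Equivalently, $L^2(X\times\Lambda)$ has a nonzero invariant vector.

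**Lemma 1.** *(a) Suppose that an invariant set $W\subset X\times D$ of finite measure meets $X\times\{d\}$ in positive measure, and that the stabiliser $\Lambda_d$ is rigid. Then $X\times\Lambda$ has an invariant set of finite positive measure.*

*(b) Finite groups are rigid. Rigidity passes to subgroups, finite index overgroups and extensions.*

*Proof.* (a) We may assume $D=\Lambda/\Lambda_d$. After normalisation, $W$ is a probability measure preserving $G$-space. A section $D\to\Lambda$ identifies the preimage of $W$ in $X\times\Lambda$ with $W\times\Lambda_d$, on which $G$ acts through a cocycle $G\times W\to\Lambda_d$. Apply rigidity of $\Lambda_d$.

(b) The finite case is clear. If $c$ takes values in $\Lambda'\le\Lambda$, then $X\times\Lambda$ is a disjoint union of copies of $X\times\Lambda'$; this handles subgroups. For a rigid subgroup $\Lambda'$ of finite index, or a rigid normal subgroup $\Lambda'$ with rigid quotient, apply (a) to $D=\Lambda/\Lambda'$. ∎

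**Lemma 2.** *If $\Lambda$ is rigid for every $G$ as in §2, then the conclusion of the Theorem holds for cocycles into $\Lambda$.*

*Proof.* First let $\Gamma=G_0$. Call a set $E$ of group elements *tight* if for every $\varepsilon>0$ there is a finite $F\subset\Lambda$ with $\mu\{x:c(g,x)\notin F\}<\varepsilon$ for all $g\in E$. Compact sets are tight, by continuity of the representation on $L^2(X\times\Lambda)$. A product of two tight sets is tight, by the cocycle identity.

Pull the action and the cocycle back to the simply connected cover $G$ of one factor. The essential union of the $G$-invariant sets of finite measure in $X\times\Lambda$ is invariant under right multiplication by $\Lambda$. So it equals $X_0\times\Lambda$ for some $G$-invariant $X_0$. Rigidity, applied to $X\setminus X_0$, shows that $X_0$ is conull. For an invariant set $W$ of finite measure and any $g\in G$,
$$\mu\{x:c(g,x)\notin F\}\le\mu\{x:(x,1)\notin W\}+|W\setminus(X\times F)|.$$
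The right side can be made arbitrarily small, so $G$ is tight. By (F3), $G_0$ is tight.

Choose a finite $F$ with $\langle g1_{X\times\{1\}},1_{X\times F}\rangle\ge\frac12$ for all $g\in G_0$. The vector of least norm in the closed convex hull of the orbit of $1_{X\times\{1\}}$ is then nonzero and $G_0$-invariant.

If $\Gamma$ is a lattice, induce the action and the cocycle to the $G_0$-space $\hat X=G_0/\Gamma\times X$. Then $L^2(\hat X\times\Lambda)=\mathrm{Ind}_\Gamma^{G_0}L^2(X\times\Lambda)$ has a nonzero invariant vector. Hence so does $L^2(X\times\Lambda)$ [BHV, Thm. E.3.1].

In both cases we obtain a $\Gamma$-invariant set $W\subset X\times\Lambda$ of finite positive measure. Its fibres are almost surely finite and satisfy $W_{gx}=c(g,x)W_x$. By ergodicity, $W_x=b(x)F$ almost everywhere, for one nonempty finite set $F$ and some Borel map $b$. Then $b(gx)^{-1}c(g,x)b(x)$ lies in the finite group $\{\lambda:\lambda F=F\}$. ∎

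From now on $G$ is fixed. It remains to prove that $\mathrm{Out}(H)$ is rigid.

## 4. A criterion for rigidity

**Proposition 3.** *Let $\bar\Lambda=\Lambda\sqcup\partial\Lambda$ be a compact metrisable space in which the countable group $\Lambda$ is discrete, open and dense. Let $D$ be a countable $\Lambda$-set, and let $m_k:\partial\Lambda\to\mathrm{Prob}(D)$ be Borel maps. Assume the following whenever $\lambda_n\in\Lambda$ converges to $z\in\partial\Lambda$.*

*(i) If $\sigma,\tau\in\Lambda$ and $\sigma\lambda_n\tau\to z'$, then $\|m_k(z')-\sigma m_k(z)\|_1\to0$ as $k\to\infty$.*

*(ii) If $\lambda_n^{-1}d$ is independent of $n$ and $m_k(z)(d)>0$ for some $k$, then $\Lambda_d$ is rigid.*

*Then $\Lambda$ is rigid.*

No action of $\Lambda$ on $\partial\Lambda$ is required.

*Proof.* Suppose that $L^2(X\times\Lambda)$ has no nonzero invariant vector for some cocycle $c$. Put $\lambda_n(x)=c(a^n,a^{-n}x)$. By weak-$*$ compactness in the dual of $L^1(X,C(\bar\Lambda))$, a subsequence of the maps $x\mapsto\delta_{\lambda_n(x)}$ converges to a measurable family $(\nu_x)$ of probability measures on $\bar\Lambda$. Along this subsequence, for measurable $A\subset X$ and open $O\subset\bar\Lambda$,
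$$\int_A\nu_x(O)\,d\mu\le\liminf_n\mu\{x\in A:\lambda_n(x)\in O\}.\tag{1}$$
By (F1), $\mu\{\lambda_n=\lambda\}=\langle a^n1_{X\times\{1\}},1_{X\times\{\lambda\}}\rangle\to0$ for each $\lambda$. So almost every $\nu_x$ is carried by $\partial\Lambda$. Define probability densities on $X\times D$ by
$$f_k(x,\cdot)=\int m_k(z)\,d\nu_x(z).$$

*The $f_k$ are almost $Q$-invariant.* Fix $q\in Q$ and put $q_n=a^{-n}qa^n$. The cocycle identity for $qa^n=a^nq_n$ gives
$$\lambda_n(qx)=c(q,x)\,\lambda_n(x)\,c(q_n,a^{-n}x)^{-1}.$$
By (Q1), the set $\{q_n\}$ is tight. So the last factor lies in a suitable finite set with probability as close to $1$ as we like, uniformly in $n$.

Along a further subsequence, the pairs $(\lambda_n(x),\lambda_n(qx))$ converge in the same sense to probability measures $\eta_x$ on $\bar\Lambda^2$. The marginals of $\eta_x$ are $\nu_x$ and $\nu_{qx}$. Let $R_{\sigma,\tau}$ be the closure of $\{(\lambda,\sigma\lambda\tau):\lambda\in\Lambda\}$. Apply the analogue of (1) to $A=\{x:c(q,x)=\sigma\}$ and to the complement of a finite union of sets $R_{\sigma,\tau}$. It shows that almost every $\eta_x$ is carried by $\bigcup_\tau R_{c(q,x),\tau}$. By (i) and dominated convergence,
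$$\|qf_k-f_k\|_1\le\iint\|m_k(z')-c(q,x)m_k(z)\|_1\,d\eta_x(z,z')\,d\mu(x)\longrightarrow0.$$

*Each $f_k$ vanishes on every $G$-invariant set $W\subset X\times D$ of finite measure.* Suppose that $A=\{x:(x,d)\in W\}$ has positive measure. By Lemma 1(a), $\Lambda_d$ is not rigid. For finite $F\subset D$, let $C_F$ be the closure of $\{\lambda:\lambda^{-1}d\in F\}$. By (ii), $m_k(z)(d)=0$ for $z\in C_F\cap\partial\Lambda$. For almost every $x\in A$, the point $a^{-n}(x,d)=(a^{-n}x,\lambda_n(x)^{-1}d)$ lies in $W$. So (1) gives
$$\int_Af_k(x,d)\,d\mu\le\int_A\nu_x(\bar\Lambda\setminus C_F)\,d\mu\le|W\setminus(X\times F)|.$$
The right side tends to $0$ as $F$ exhausts $D$.

Thus the unit vectors $\sqrt{f_k}$ lie in the orthogonal complement of the $G$-invariant vectors of $L^2(X\times D)$. They satisfy $\|q\sqrt{f_k}-\sqrt{f_k}\|_2^2\le\|qf_k-f_k\|_1\to0$ for all $q\in Q$. This contradicts (Q2). ∎

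In particular, **torsion-free hyperbolic groups are rigid**. Take $D=\Lambda$, the Gromov compactification, and the maps of (F4); here $\sigma\lambda_n\tau\to\sigma z$. This includes $\mathbb Z$, so **polycyclic groups are rigid** by Lemma 1.

## 5. Measures attached to trees

In this section $H$ is a non-cyclic torsion-free hyperbolic group. A minimal $H$-tree other than a point is a countable union of axes. It therefore has an invariant $\sigma$-finite length measure, to which all measure-theoretic terms refer. All but countably many of its points are *regular*, meaning that they have exactly two directions.

### Best returns

Let $T$ be an $H$-tree with cyclic arc stabilisers. Let $I$ be an oriented arc, parametrised isometrically by $\gamma:[0,r]\to T$. Call $h\in H$ a *return* of $I$ if, for some $t(h)\in(0,r)$,
$$h\gamma(s)=\gamma(t(h)+s)\quad\text{for all small }s\ge0.$$
Let $u(h)\in(0,r-t(h)]$ be the largest $s$ for which this equality holds. A return is hyperbolic with translation length $t(h)$, because $\gamma(0)$, $h\gamma(0)$, $h^2\gamma(0)$ are distinct and aligned in this order.

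Call $I$ *recurrent* if it has returns with $t(h)$ arbitrarily small. This depends only on the initial direction of $I$. Call a return $h$ *best* if $u(g)<u(h)$ for every return $g$ with $t(g)<t(h)$.

**Lemma 4.** *Let $I$ be recurrent.*

*(a) No nontrivial element fixes an initial arc of $I$. In particular, a return $h$ is determined by $t(h)$.*

*(b) For each $\delta>0$, only finitely many returns have $u(h)\ge\delta$.*

*(c) The best returns, listed by decreasing $t$, form an infinite sequence $h_1(I),h_2(I),\dots$. Two arcs with the same initial direction give the same sequence after finitely many terms are deleted from each.*

*Proof.* (a) Suppose $g\ne1$ fixes $\gamma[0,\varepsilon]$, and take a return $h$ with $t(h)<\varepsilon$. Then $g$ and $hgh^{-1}$ fix a common arc, so they lie in a cyclic group. By malnormality, $g$ and $h$ lie in a cyclic group. This is impossible, since $g$ is elliptic and $h$ is hyperbolic.

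(b) Suppose there are infinitely many. Among them are pairs $h,h'$ with $t(h')-t(h)$ positive and arbitrarily small. When this difference is less than $\delta/2$, the element $g=h^{-1}h'$ is a return with
$$t(g)=t(h')-t(h)<\delta/2<u(g).$$
If $g,g'$ are two such elements, then $gg'$ and $g'g$ both send $\gamma(s)$ to $\gamma(t(g)+t(g')+s)$ for small $s$. By (a), $g$ and $g'$ commute. So all these elements lie in one cyclic group. But a cyclic group cannot contain arbitrarily small positive translation lengths.

(c) Among the returns with $t<\varepsilon$, first maximise $u$ and then minimise $t$. This is possible by (b), and it produces a best return. So there are best returns with $t$ arbitrarily small. If $h$ is best, then the best returns with larger $t$ have larger $u$, so there are finitely many of them. This gives the sequence.

For the last claim it suffices to compare $I$ with $\gamma[0,r']$, where $r'<r$. By (b), $t(h)+u(h)<r'$ once $t(h)$ is small enough. So for small $t$ the two arcs have the same returns, with the same values of $u$. ∎

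The definition of the $h_i(I)$ uses only the order along $I$ of the points $h\gamma(0)$, and of the far endpoints of the arcs $I\cap h^{-1}I$. Let $\alpha\in\mathrm{Aut}(H)$, and let $\Phi:T\to T'$ be a homeomorphism that is *$\alpha$-equivariant*, meaning $\Phi(hy)=\alpha(h)\Phi(y)$. Then
$$h_i(\Phi I)=\alpha(h_i(I)).\tag{2}$$
In particular, $h_i(gI)=gh_i(I)g^{-1}$ for $g\in H$.

### Ergodic components

To choose a typical arc in a canonical way, we need the following finiteness statement.

**Lemma 5.** *Let $T$ be a minimal $H$-tree with trivial arc stabilisers. Suppose that every measurable set meeting each orbit at most once is null. Then, up to a null set, $T$ is a finite union of ergodic invariant sets.*

*Proof.* A *model* of $T$ is a connected graph $Y$ with a cocompact $H$-action, together with an equivariant map $f:Y\to T$ that sends each edge homeomorphically onto an arc. To get one, map the Cayley graph to $T$ and collapse the edges whose image is a point. No nontrivial element fixes or flips an arc, so $H$ acts freely on the edges of a model.

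Call a vertex *heavy* if its stabiliser is nontrivial. We argue by induction on
$$\xi(Y)=2\,b_1(Y/H)+\#\{\text{orbits of heavy vertices}\}.$$
We may assume that $T$ is not a point.

We use two equivariant moves: collapsing an edge, and folding two edges that have the same origin and lie in different orbits. Each move removes one edge of $Y/H$ and identifies two vertices of $Y$. If these vertices are in the same orbit, then $b_1$ drops by one and at most one heavy orbit is created. Otherwise $b_1$ is unchanged, and the resulting vertex is heavy only if one of the two was. Hence:

$(*)$ *A move never increases $\xi$. It decreases $\xi$ if the two vertices are in the same orbit or are both heavy.*

*Step 1: folding.* The map $f$ is not injective, since otherwise the image of an open edge would meet each orbit at most once. As $T$ is a tree, there are two edges $e,e'$ with the same origin whose images share an initial arc. Let $J$ be the longest such arc. No translate of the lift of $J$ in $e$ overlaps the lift in $e'$, since the translating element would fix or flip an arc. Subdivide so that the two lifts are edges, and fold them. Repeating this gives an infinite sequence of models $Y=Y_0\to Y_1\to\cdots$.

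A vertex of $Y_{n+1}$ that does not come from a vertex of $Y_n$ lies where $f(e)$ and $f(e')$ diverge. Its edges leave in three different directions of $T$, so its valence is at least $3$ at all later stages. Thus each vertex of valence at most $2$ in $Y_n/H$ is heavy or comes from $Y_0$. By $(*)$, the number of such vertices and $b_1(Y_n/H)$ are bounded. So $Y_n/H$ has at most $M$ edges, for some $M$ independent of $n$.

*Step 2: an arc that meets few ergodic components.* View each edge of $Y_0$ as an arc of $T$. The vertices of $Y_n$ cut these arcs into *tiles*. The partitions are nested, and at each stage every tile is a translate of one of at most $M$ arcs.

A fold that needs no subdivision lowers the number of edge orbits, so infinitely many folds subdivide. Hence some edge $I$ of $Y_0$ receives infinitely many cut points. Let $Z\subset I$ be their closure. The length of a component of $I\setminus Z$ is the limit of the lengths of the tiles containing it. So these components have at most $M$ different lengths, and there are finitely many of them. Since $Z$ is infinite, it contains an arc $I_0$.

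The tiles containing an interior point of $I_0$ shrink to that point. By the Lebesgue density theorem, an invariant set that meets $I_0$ in positive measure fills more than half of some tile at every late stage. Two disjoint invariant sets cannot do this for tiles that are translates of each other. So $HI_0$ is a union of at most $M$ ergodic sets.

*Step 3: collapsing.* Let $B=T\setminus HI_0$. Let $\pi:T\to T'$ be the metric quotient for the pseudometric $(x,y)\mapsto\mathrm{length}([x,y]\cap B)$. Then $T'$ is a minimal $H$-tree. A regular density point of $B$ is the only point in its fibre. So $\pi$ restricts to an equivariant isomorphism of measure spaces $B\to T'$. An element fixing an arc of $T'$ fixes two points whose fibres are singletons, so it is trivial. Thus $T'$ satisfies the hypotheses of the lemma, and it suffices to find a model of $T'$ with smaller $\xi$.

Choose $n$ so that $I_0$ contains more than $2M$ tiles. Collapse all edges of $Y_n$ that map to points of $T'$; this gives a model of $T'$. The collapsed subgraph contains an embedded path with more than $2M$ edges. The projection of this path to $Y_n/H$ can backtrack only at heavy vertices. In a tree with at most $M$ edges and at most one heavy vertex, such a path has at most $2M$ edges. So the collapsed subgraph of $Y_n/H$ contains a cycle or joins two heavy vertices. By $(*)$, $\xi$ decreases. ∎

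### The measures

Let $D$ be the disjoint union of the set of conjugacy classes of $H$ and the set of isomorphism classes of splittings with one edge orbit. It is an $\mathrm{Out}(H)$-set. It is countable, because edge and vertex groups are finitely generated.

**Proposition 6.** *Consider minimal based $H$-trees $(T,p)$, not reduced to a point, whose arc stabilisers are trivial or maximal cyclic. One can attach to each of them measures $m_k(T)\in\mathrm{Prob}(D)$, $k\ge1$, with the following properties.*

*(a) If $m_k(T)(d)>0$, then $d$ is either the conjugacy class of an element hyperbolic in $T$, or a splitting in which every element elliptic in $T$ is elliptic.*

*(b) If there is an $\alpha$-equivariant bi-Lipschitz homeomorphism $\Phi:T\to T'$, not necessarily preserving base points, then $\|m_k(T')-\alpha\,m_k(T)\|_1\to0$.*

*(c) $m_k(T)$ is a Borel function of $z=(d(p,hp))_{h\in H}$.*

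*Proof.* Let $K=\bigcup_{s\in S}[p,sp]$. Every arc is covered by finitely many translates of $K$. Call a regular point $y$ *discrete* if $Hy\cap K$ is finite; equivalently, $Hy$ meets every arc in a finite set. There are two cases, and $\Phi$ preserves each of them.

*Case 1: the discrete points have positive measure.* Let $y$ be discrete. If $g$ fixes $y$, then $g^2$ fixes an arc around $y$, and hence so does $g$. So the stabiliser of $y$ is trivial or maximal cyclic, and it does not swap the two directions at $y$.

Given discrete points $y_1,\dots,y_n$, form the simplicial tree whose edges are the points of $\bigcup_iHy_i$ and whose vertices are the complementary components. It is minimal because $T$ is. The two edges at a vertex of valence $2$ lie in different orbits. Indeed, an element that fixes the vertex and swaps the edges would have its square in an edge stabiliser, which is impossible. An element that translates one edge to the other would force the tree to be a line, and $H$ to be cyclic.

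Taking $n=1$, each discrete point $y$ gives a splitting $\Sigma_y\in D$. If edges from $Hy_i$ and $Hy_j$ meet at a vertex of valence $2$, then $\Sigma_{y_i}=\Sigma_{y_j}$. So $n$ distinct splittings $\Sigma_{y_i}$ give a splitting with $n$ edge orbits. By (F6), there are finitely many distinct $\Sigma_y$.

For every $k$, let $m_k(T)$ be uniform on the splittings that equal $\Sigma_y$ for a set of $y$ of positive measure. Properties (a) and (b) are immediate.

*Case 2: $Hy\cap K$ is infinite for almost every $y$.* Invariance of length gives, for measurable $W\subset T$,
$$\int_W\#(Hy\cap K)\,dy=\int_K\#(Hy\cap W)\,dy.$$
So a set that meets each orbit a bounded number of times is null.

Fix an arc $[x,x']$ of length $r$, and fix $\varepsilon>0$. Let $W$ be the set of regular interior points $y$ such that $[y,x']$ has no return with $t<\varepsilon$. Two points of $W$ whose forward directions are in the same orbit are at least $\varepsilon$ apart. So $W$ meets each orbit at most $2(1+r/\varepsilon)$ times, and it is null. It follows that both directions at almost every point are recurrent. By Lemma 4(a), arc stabilisers are trivial. By Lemma 5, $T$ has finitely many ergodic components $A_1,\dots,A_N$, each of positive measure.

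Enumerate $H$. For $y\in T$, let $g_y$ be the first element with $y\in[p,g_yp]$. For almost every $y$, the arcs $I_y^-=[y,p]$ and $I_y^+=[y,g_yp]$ are recurrent and represent the two directions at $y$. Writing $[h]$ for the conjugacy class of $h$, put
$$m_k(y)=\frac1{2k}\sum_{i=1}^k\left(\delta_{[h_i(I_y^-)]}+\delta_{[h_i(I_y^+)]}\right).$$
By Lemma 4(c) and (2), for almost every $y$ and all $g\in H$,
$$\|m_k(gy)-m_k(y)\|_1\to0,\qquad\|m_k(\Phi y)-\alpha\,m_k(y)\|_1\to0.\tag{3}$$
Let $\theta$ be the average of the normalised length measures on the $N$ sets $A_j\cap K$. Define
$$m_k(T)=\int m_k(y)\,d\theta(y).$$
Returns are hyperbolic, so (a) holds.

Let $\theta_1$ be any other absolutely continuous probability measure that gives each $A_j$ mass $1/N$. We claim that $\|\int m_k\,d\theta-\int m_k\,d\theta_1\|_1\to0$. Otherwise there are $\varepsilon>0$ and unit vectors $\psi_k\in\ell^\infty(D)$ such that the functions $F_k(y)=\langle\psi_k,m_k(y)\rangle$ satisfy $\int F_k\,d\theta-\int F_k\,d\theta_1\ge\varepsilon$ along a subsequence. Let $F$ be a weak-$*$ limit point of this subsequence in $L^\infty(T)$. By (3) and dominated convergence, $F$ is $H$-invariant. So $F$ is constant on each $A_j$, and $\int F\,d\theta=\int F\,d\theta_1$. This contradiction proves the claim.

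The map $\Phi$ preserves null sets, so it matches the ergodic components of $T$ and $T'$. Apply the claim in $T'$ to $\theta_1=\Phi_*\theta$. Together with (3), this gives (b).

*Measurability.* Encode $y$ by $(g_y,d(p,y))\in H\times\mathbb R$. The distance between the points encoded by $(g,t)$ and $(g',t')$ is
$$t+t'-\min\{2t,\ 2t',\ z(g)+z(g')-z(g^{-1}g')\}.$$
Thus $T$ becomes a subset of $H\times\mathbb R$ carrying Lebesgue measure. This subset, the metric and the action are jointly Borel in $z$ and the points.

Regularity, discreteness and best returns are defined by countably many conditions on distances. For $y\notin Hp$, the splitting $\Sigma_y$ is determined by the function $h\mapsto\#(Hy\cap[p,hp])$, and only countably many such functions occur. So all these objects are Borel in $(z,y)$.

It remains to treat $\theta$. Let $E_z$ be the orthogonal projection of $L^2(H\times\mathbb R)$ onto the functions supported in $K$ that satisfy $f\circ h=f$ on $K\cap h^{-1}K$ for all $h$. This subspace is the common kernel of countably many Borel families of bounded operators, so $E_z$ is Borel in $z$. For a fixed orthonormal basis $(e_i)$,
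$$\sum_i|E_ze_i|^2=\sum_{j=1}^N\frac{1_{A_j\cap K}}{\mathrm{length}(A_j\cap K)}.$$
After normalisation, this is the density of $\theta$. This proves (c). ∎

## 6. Proof of the Theorem

Let $\mathcal P\subset H$ be invariant under conjugation. Let $\mathrm{Out}(H;\mathcal P)$ be the group of outer automorphisms that fix each conjugacy class in $\mathcal P$. Let $\kappa(H,\mathcal P)$ be the largest number of edge orbits of a splitting in which every element of $\mathcal P$ is elliptic. It is finite by (F6).

We prove by induction on $\kappa(H,\mathcal P)$ that $\Lambda=\mathrm{Out}(H;\mathcal P)$ is rigid, for all torsion-free hyperbolic $H$ and all $\mathcal P$. The case $\mathcal P=\emptyset$ gives the Theorem, by Lemma 2. We may assume that $\Lambda$ is infinite, so $H$ is not cyclic.

### Step 1: stabilisers of splittings

*Let $\Sigma$ be a splitting with one edge orbit, in which every element of $\mathcal P$ is elliptic. Then its stabiliser $\Lambda_\Sigma$ is rigid.*

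This step is standard Bass–Serre theory; compare [Le]. Let $e=[u,v]$ be an edge, and let $A,B,C$ be the stabilisers of $u,v,e$. Let $\mathcal P_A$ be the union of $\mathcal P\cap A$ and the stabilisers of the edges at $u$. Define $\mathcal P_B$ in the same way.

Edge stabilisers are closed under taking roots, so $A$ is too. Hence maximal cyclic subgroups of $A$ are maximal cyclic in $H$. Take a splitting of $A$ in which $\mathcal P_A$ is elliptic. Insert it equivariantly in place of $u$, attaching each incident edge to a vertex fixed by its stabiliser. The result is a splitting of $H$ with one more edge orbit, in which $\mathcal P$ is elliptic. Therefore $\kappa(A,\mathcal P_A)<\kappa(H,\mathcal P)$. By (F6) and induction, $\mathrm{Out}(A;\mathcal P_A)$ is rigid. The same holds for $B$.

An automorphism $\phi$ representing an element of $\Lambda_\Sigma$ is realised by a $\phi$-equivariant automorphism $\hat\phi$ of $\Sigma$. It is unique, because $\Sigma$ is minimal and is not a line. Let $E$ be the group of those $\phi$ for which $\hat\phi$ fixes $u$ and $v$, and $\phi|_C=\mathrm{id}$. Its image $\bar E$ has index at most $4$ in $\Lambda_\Sigma$. The inner automorphisms in $E$ are the conjugations by elements of $C$. We claim that restriction gives a homomorphism
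$$\bar E\to\mathrm{Out}(A;\mathcal P_A)\times\mathrm{Out}(B;\mathcal P_B).\tag{4}$$
Let $\phi\in E$ and $w\in\mathcal P_A$. If $w$ fixes an edge $ge$ at $u$, then $\phi(w)$ is the conjugate of $w$ by $\phi(g)g^{-1}$. This element agrees with $\hat\phi$ on $ge$, so it lies in $A$. Otherwise $w\in\mathcal P$ fixes only $u$. Then $\phi(w)=gwg^{-1}$ also fixes only $u$, so $g\in A$. The same argument applies to $B$, which proves the claim.

By Lemma 1, it remains to show that the kernel of (4) is rigid. This kernel is the image of the group $N\le E$ of automorphisms that are inner on both $A$ and $B$.

The restriction map $N\to\mathrm{Inn}(A)\times\mathrm{Inn}(B)$ has cyclic kernel. For an amalgam, it is injective. For an HNN extension with $v=tu$, an element of the kernel is the identity on $A$ and sends $t$ to $tw$, with $w$ in the centre of $A$.

If $C=1$, then $N$ embeds in $\bar E$. Each of $\mathrm{Inn}(A)$ and $\mathrm{Inn}(B)$ is trivial or torsion-free hyperbolic, so $N$ is rigid. If $C\ne1$, the conjugating elements centralise $C$, so they lie in $C$. Then $N$ and its image in $\bar E$ are polycyclic, hence rigid. This completes Step 1.

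### Step 2: applying the criterion

For $\lambda\in\Lambda$, choose a representative $\phi_\lambda$ of $\lambda^{-1}$ that minimises $L_\lambda=\max_{s\in S}|\phi_\lambda(s)|$. Then $L_\lambda\to\infty$ as $\lambda$ leaves finite sets. Put $z_\lambda(h)=|\phi_\lambda(h)|/L_\lambda$. Let $\bar\Lambda$ be the closure of $\{(\lambda,z_\lambda)\}$ in the compact metrisable space
$$(\Lambda\cup\{\infty\})\times\prod_{h\in H}[0,|h|].$$
By (F5), a boundary point is a function $z(h)=d(p,hp)$, and it determines a based tree $T_z$ as in Proposition 6. Set $m_k(z)=m_k(T_z)$. These maps are Borel by Proposition 6(c).

Let $\lambda_n\to z\in\partial\Lambda$, with chosen representatives $\phi_n$ and scales $L_n$. We check the two conditions of Proposition 3.

*Condition (i).* Suppose $\sigma\lambda_n\tau\to z'$, with chosen representatives $\phi_n'$ and scales $L_n'$. Let $\alpha$ represent $\sigma$, and let $\beta$ represent $\tau^{-1}$. There are $g_n\in H$ with
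$$\phi_n'=\mathrm{ad}_{g_n}\circ\beta\circ\phi_n\circ\alpha^{-1}.$$
Minimality of the scales gives $L_n'=O(L_n)$ and $L_n=O(L_n')$. The bijections $\Phi_n(x)=g_n\beta(x)$ of $H$ are uniformly bi-Lipschitz and satisfy
$$\Phi_n(\phi_n(h)x)=\phi_n'(\alpha(h))\,\Phi_n(x).$$

Each $\phi_n'(s)$, $s\in S$, moves both $1$ and $g_n$ by $O(L_n')$. By hyperbolicity, it moves every point of a geodesic $[1,g_n]$ by $O(L_n')$. If $\lim_\omega|g_n|/L_n'=\infty$, these geodesics would converge to a ray whose end is fixed by $H$. This was excluded in §2, so the limit is finite.

The $\Phi_n$ therefore induce an $\alpha$-equivariant bi-Lipschitz homeomorphism between the two asymptotic cones. It sends the minimal subtree $T_z$ onto $T_{z'}$. Proposition 6(b) now gives (i).

*Condition (ii).* If the conjugacy class $\lambda_n^{-1}[w]$ is independent of $n$, then $\|\phi_n(w)\|$ is constant. So $w$ is elliptic in $T_z$, by (F5). In particular, every element of $\mathcal P$ is elliptic in $T_z$.

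Now suppose that $\lambda_n^{-1}d$ is independent of $n$ and $m_k(z)(d)>0$. By the previous paragraph and Proposition 6(a), $d$ is not a conjugacy class. So $d$ is a splitting in which every element of $\mathcal P$ is elliptic. Its stabiliser is rigid by Step 1.

By Proposition 3, $\Lambda$ is rigid. This completes the induction and the proof of the Theorem. ∎
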